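\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Newman's theorem in several variables]{Newman's theorem in several variables via resolution of singularities and preparation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal rate of uniform rational approximation for two classes of functions of $d$ real variables. For a continuous semi-algebraic function on a compact set we prove, {\it in every dimension and whatever its singularities}, that the error in degree $n$ satisfies
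$$
E_n\le C\exp(-c\sqrt n).
$$
This is the rate found by Newman for $|x|$. For a continuous subanalytic function of $d\ge2$ variables we prove that
$$
E_n\le C\exp\big(-c\,n^{1/\max(3,d)}\big),
$$
and that {\it this exponent is best possible for each $d$}. We also show that the function $|y-g(x)|$, with $g$ analytic, has Newman's rate only if $g$ is algebraic. The upper bounds adapt the method by which Cluckers, Friedland and Yomdin construct doubling coverings.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

We start with the quantity to be estimated. A rational function on $\R^d$ has degree at most $n$ if it is written as $P/Q$, where $P$ and $Q$ are real polynomials of total degree at most $n$. For a continuous function $f$ on a compact set $X\subset\R^d$ put
$$
E_n(f,X)=\inf\ \max_{x\in X}\Big|f(x)-\frac{P(x)}{Q(x)}\Big| ,
$$
the infimum being over all such quotients with $Q\neq0$ on $X$. Let $I=[-1,1]$. Polynomials of degree $n$ approximate $|x|$ on $I$ only to within a multiple of $1/n$, while Newman \cite{N} proved in 1964 that
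\begin{equation}\label{eq:newman}
\tfrac12e^{-9\sqrt n}\le E_n(|x|,I)\le 3e^{-\sqrt n},\qquad n\ge5 .
\end{equation}

In one variable this ``root-exponential'' rate is well understood. It was extended to piecewise analytic functions by Sz\"usz and Tur\'an \cite{ST}, and to branch points such as $x^\alpha$ by Gonchar \cite{G67}. Stahl \cite{St} found the exact asymptotics for $x^\alpha$. The same rate underlies numerical methods for corner singularities, see \cite{GT} and the survey \cite{Tr}.

Much less is known in several variables, where the singular set may have positive dimension and singularities of its own. For classes of finite smoothness one has rates which are powers of $n$, see \cite{DY}. Newman's approximant can be substituted into explicit formulas. This was done for Boolean combinations of sign conditions by Beigel, Reingold and Spielman \cite{BRS}, and for piecewise linear networks by Telgarsky \cite{Te}, with a degree that grows with the depth of the formula. The closest work to ours is that of Boull\'e, Herremans and Huybrechs \cite{BHH}. They construct approximants to functions with lines or curves of singularities, using tensor products and curves of poles which cluster near the singular curve. To our knowledge, it has remained open whether \eqref{eq:newman} extends to arbitrary algebraic singularities, or to arbitrary analytic ones, in any dimension $d\ge2$. We show that the answer is yes in the first case and no in the second, and we find the rate which replaces it.

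To see where the difficulty lies, note that \eqref{eq:newman} gives accuracy $\delta$ in degree of order $(\log 1/\delta)^2$. Degrees multiply under composition, so each layer of nested radicals costs another such factor. Moreover, a general algebraic function is not given by radicals. One may try instead to patch Taylor polynomials on Whitney balls which avoid the singular set, but for $d\ge2$ the number of these balls is in general a power of $1/\delta$.

Cluckers, Friedland and Yomdin \cite{CFY} overcame the latter obstacle for another problem, that of covering a set by analytic charts which extend to larger balls. They discard the $\delta$-neighborhood of a set of lower dimension, and make the rest monomial by resolution of singularities or by preparation. The monomial model is then covered one coordinate at a time, with about $\log 1/\delta$ Whitney disks for each. This gives $C(\log1/\delta)^d$ doubling charts in dimension $d$. We follow this scheme, although we do not use their theorems. Each Whitney disk contributes about $\log 1/\delta$ to the degree. When the coordinates are combined, {\it the numbers of charts multiply but the degrees only add}, and so the dimension disappears from the exponent.

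\begin{thm}[Semi-algebraic functions] \label{thm:sa}
Let $X\subset\R^d$ be a compact semi-algebraic set and let $f:X\to\R$ be continuous and semi-algebraic. There are $C,c>0$, depending on $f$, such that
$$
E_n(f,X)\le C\exp(-c\sqrt n)\quad\mbox{for all } n\ge1.
$$
The same holds for $f=F\circ a$, where $a:X\to\R^m$ is continuous and semi-algebraic and $F$ is real analytic near $a(X)$.
\end{thm}

By \eqref{eq:newman}, the exponent $1/2$ cannot be increased. The theorem applies, for instance, to the distance from a semi-algebraic set and to the eigenvalues of a symmetric matrix with polynomial entries. The next result shows that algebraicity is needed, even for a smooth singular set.

\begin{thm}[Transcendental singular sets] \label{thm:alg}
Let $d\ge2$, let $g$ be real analytic near $I^{d-1}$ with $|g|\le1/2$ on $I^{d-1}$, and put $f(x,y)=|y-g(x)|$. Suppose that $E_n(f,I^d)<\exp(-c\sqrt n)$ for some $c>0$ and infinitely many $n$. Then $g$ is algebraic.
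\end{thm}

Thus Newman's rate fails already for $|y-e^x/6|$. For analytic singularities we obtain the following. Throughout, subanalytic means globally subanalytic.

\begin{thm}[Subanalytic functions] \label{thm:sub}
Let $d\ge2$, let $X\subset\R^d$ be a compact subanalytic set and let $f:X\to\R$ be continuous and subanalytic. There are $C,c>0$, depending on $f$, such that
$$
E_n(f,X)\le C\exp\big(-c\,n^{1/\max(3,d)}\big)\quad\mbox{for all } n\ge1.
$$
If $X$ is semi-algebraic and $f=\Phi(g_1,\ldots,g_k)$, with $\Phi$ semi-algebraic and the $g_i$ analytic near $X$, then the bound holds with the exponent $1/3$ for every $d$.
\end{thm}

\begin{thm}[Sharpness] \label{thm:sharp}
Let $d\ge2$ and let $\omega(n)\to\infty$, however slowly. There is a continuous subanalytic function $f$ on $I^d$ such that
$$
E_n(f,I^d)\ge\exp\big(-\omega(n)\,n^{1/\max(3,d)}\big)
$$
for infinitely many $n$. For $d=2$ one can take $f=|y-g(x)|$ with $g$ analytic near $I$.
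\end{thm}

In Section \ref{sec:sa} we prove Theorem \ref{thm:sa} by resolution of singularities. Section \ref{sec:sub} adds the preparation theorem and gives Theorem \ref{thm:sub}. In both cases the denominators which we construct are positive on all of $\R^d$. Theorems \ref{thm:sharp} and \ref{thm:alg} are proved in Section \ref{sec:lower}, which is independent of the other sections.

\section{Proof of Theorem \ref{thm:sa}} \label{sec:sa}

The proof has two parts. We first approximate $f$ outside the $\delta$-neighborhood of a set of lower dimension, where it can be reduced to monomials. We then recover the missing neighborhood from finitely many translates of the approximant.

We use the basic properties of semi-algebraic and subanalytic sets, see \cite{BCR,DM}. These are stability under first order definitions, cell decomposition, dimension theory and definable choice. Also, a subanalytic function of one variable has a convergent Puiseux expansion on either side of every point. In particular, a continuous subanalytic function on a compact set is H\"older continuous.

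\subsection{Approximation outside a $\delta$-neighborhood}

Put $\Omega=(-2,2)^d$. Call a subset of $\R^d$ {\it thin} if it is subanalytic of dimension less than $d$. We write $S_\delta$ for the open $\delta$-neighborhood of $S$, and $\one_U$ for the indicator function of $U$.

\begin{defin}[Cost] \label{def:cost}
Let $U\subset\Omega$ be open and subanalytic, and let $\gamma\ge0$. A subanalytic function $h$ has cost $\gamma$ on $U$ if there are a compact thin set $S\supset\partial U$ and a constant $C$ with the following property. For each $0<\delta\le1/e$ there is a rational function $R$ of degree at most $C(\log1/\delta)^\gamma$, whose denominator has no zero on $U\setminus S_\delta$, such that
$$
|h-R|\le\delta\quad\mbox{on } U\setminus S_\delta .
$$
\end{defin}

The sets $U\setminus S_\delta$ are compact. Since $S$ may be enlarged, changing $h$ on a thin set does not affect its cost. Replacing $\delta$ by a fixed power of $\delta$ changes only $C$. Hence we may demand the error $\delta^\kappa$ for any fixed $\kappa$, and it is enough to achieve the error $O(\delta)$.

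Call $F:\R^m\to\R$ {\it restricted analytic} if there is a compact semi-algebraic set $K$ such that $F$ vanishes outside $K$ and agrees on $K$ with a function analytic near $K$. A function analytic near a compact set agrees on that set with a restricted analytic function, since the set can be covered by finitely many small boxes.

Here are the two parts of the proof.

\begin{prp} \label{prp:cost2}
If $a:\Omega\to\R^m$ is semi-algebraic and $F$ is restricted analytic, then $F\circ a$ has cost $2$ on $\Omega$.
\end{prp}

\begin{prp} \label{prp:uniform}
Let $f$ be a continuous subanalytic function on a compact set $X\subset I^d$. Let $\pi:\Omega\to X$ be a subanalytic map which sends each point to a nearest point of $X$. If $f\circ\pi$ has cost $\gamma>0$ on $\Omega$, then
$$
E_n(f,X)\le C\exp(-c\,n^{1/\gamma})
$$
for some $C,c>0$ and all $n\ge1$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:sa}]
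It suffices to treat $f=F\circ a$. After rescaling, $X\subset I^d$. Choose a semi-algebraic nearest point map $\pi$. Then $f\circ\pi=F\circ(a\circ\pi)$ has cost $2$ by Proposition \ref{prp:cost2}, and Proposition \ref{prp:uniform} applies with $\gamma=2$.
\end{proof}

\subsection{The monomial case}

The following estimate is classical. Its proof combines Newman's product with the Hermite--Walsh interpolation formula, compare \cite{N,G67,GT}. We include it in order to show how a doubling covering determines the degree.

\begin{prp} \label{prp:model}
Let $0<\alpha\le1$ and $0<\delta\le1/e$. There is a rational function $r$ of one variable, of degree at most $C(\log1/\delta)^2$ and with denominator positive on $(0,\infty)$, such that $|t^\alpha-r(t)|\le\delta$ on $[\delta,1]$. The constant $C$ is absolute.
\end{prp}

\begin{proof}
Let $L=\lceil\log_2(1/\delta)\rceil$. For $0\le k\le L$ the chart $z\mapsto2^{-k}(3+z)/(3-z)$ maps the disk $|z|<3$ conformally onto the right half-plane. The image of $|z|\le1$ is the disk with diameter $[2^{-k-1},2^{-k+1}]$, and these $L+1$ disks cover $[\delta,1]$. We assign to each chart a zero of order $M$, by putting
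$$
B(t)=\prod_{k=0}^{L}\Big(\frac{t-2^{-k}}{t+2^{-k}}\Big)^M .
$$
On $[\delta,1]$ every fraction has modulus at most $1$, and at each point one of them has modulus at most $1/3$. So $|B|\le3^{-M}$ there.

Let $\Gamma$ be the boundary of the half-disk $\{|\zeta|\le8,\ \operatorname{Re}\zeta\ge0\}$. On the imaginary axis $|B|=1$. On the arc the $k$-th fraction has modulus at least $1-2^{-k-2}$, and the product of these numbers is at least $1/2$. So $|B|\ge2^{-M}$ on $\Gamma$. Define
$$
r(t)=\frac1{2\pi i}\int_\Gamma\zeta^\alpha\Big(1-\frac{B(t)}{B(\zeta)}\Big)\frac{d\zeta}{\zeta-t}.
$$
The integrand has no pole at $t=\zeta$. Hence $r$ is a rational function of degree at most $M(L+1)$ with the same denominator as $B$, and it is real by symmetry. For $t\in[\delta,1]$, Cauchy's formula gives
$$
|t^\alpha-r(t)|=\Big|\frac{B(t)}{2\pi}\int_\Gamma\frac{\zeta^\alpha\,d\zeta}{B(\zeta)(\zeta-t)}\Big|\le\frac{60}{\delta}\Big(\frac23\Big)^M .
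$$
This is at most $\delta$ for an $M$ of order $\log1/\delta$.
\end{proof}

For a function $h$ we put $h^*=1/h$ where $h\ne0$, and $h^*=0$ elsewhere. By a {\it standard series} we mean a real power series converging on the polydisk of radius $3$ about the origin.

\begin{lem} \label{lem:calculus}
Let $h,h_1,\ldots,h_\ell$ have cost $\gamma$ on $U$.
\begin{enumerate}
\item The functions $h_1+h_2$, $h_1h_2$ and $h^*$ have cost $\gamma$ on $U$.
\item If $|h_i|\le1$ for all $i$ and $G$ is a standard series, then $G(h_1,\ldots,h_\ell)$ has cost $\gamma+1$ on $U$.
\item The functions $|h|^\alpha$, for rational $\alpha\in(0,1]$, and $\sign h$ have cost $\gamma+2$ on $U$.
\item If $\one_U$ has cost $\gamma$ on $\Omega$, then so does the extension of $h$ by zero.
\end{enumerate}
\end{lem}

\begin{proof}
Take one set $S$ for all the functions involved, and enlarge it so that $h$, $h^*$ and the $h_i$ are continuous on $U\setminus S$. The maximum of their moduli on $U\setminus S_\delta$ is a finite, monotone, subanalytic function of $\delta$. By its Puiseux expansion there is $\kappa\ge1$ such that, for all $\delta\le1/e$,
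\begin{equation}\label{eq:loj}
|h|,\ |h^*|,\ |h_i|\le\delta^{-\kappa}\quad\mbox{on } U\setminus S_\delta .
\end{equation}

(1) For sums and products use \eqref{eq:loj} and approximants with error $\delta^{\kappa+1}$. For $h^*$ put $\tau=\delta^{3\kappa+1}$. Then $|h^*-h/(h^2+\tau)|\le\tau|h^*|^3\le\delta$. The function $t/(t^2+\tau)$ has Lipschitz constant $1/\tau$, so we may substitute in it an approximant of $h$ with error $\tau\delta$.

(2) A Taylor polynomial of degree $O(\log1/\delta)$ approximates $G$ within $\delta$ on $[-2,2]^\ell$, and $G$ is Lipschitz there. Substitute the approximants of the $h_i$ in this polynomial.

(3) Suppose first that $h>0$. Take an approximant $R$ of $h$ with error at most $\min(\delta^{\kappa+1},\delta^{1/\alpha})$, so that $|R^\alpha-h^\alpha|\le\delta$. With $\lambda=2\delta^{-\kappa}$ we have $\delta^{2\kappa+2}\le R/\lambda\le1$ on $U\setminus S_\delta$. Let $r$ be given by Proposition \ref{prp:model} with $\delta^{2\kappa+2}$ in place of $\delta$. Then $\lambda^\alpha r(R/\lambda)$ is within $2\delta$ of $h^\alpha$, and its degree is $O((\log1/\delta)^{\gamma+2})$. The general case follows from (1) and the identities
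$$
|h|^\alpha=hh^*\,(h^2+1-hh^*)^{\alpha/2},\qquad \sign h=|h|\,h^* .
$$

(4) Let $R=P/Q$ approximate $h$ within $\delta$. Put $\tau=\delta^{2\kappa}$ and
$$
\hat R=\frac{PQ}{Q^2+\tau^2P^2+\eta},\qquad\eta>0 .
$$
Then $|\hat R|\le1/\tau$ on all of $\R^d$. As $\eta\to0$, the function $\hat R$ tends to $R/(1+\tau^2R^2)$ uniformly on the compact set $U\setminus S_\delta$. This limit differs from $R$ by at most $\tau^2|R|^3=O(\delta)$. Fix a small $\eta$, and multiply $\hat R$ by an approximant of $\one_U$ with error $\tau\delta$ on $\Omega\setminus S_\delta$.
\end{proof}

The expensive operation (3) should be used only once, and never inside a composition. The next definition keeps track of this. For Theorem \ref{thm:sa} we need only $j=0$; the other values are used in Section \ref{sec:sub}. Functions on $\Omega$ which agree outside a thin set are identified.

\begin{defin}[The classes $\cL_j$ and $\cA_j$] \label{def:levels}
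Let $j\ge0$ be an integer. An open subanalytic set $U\subset\Omega$ is $j$-admissible if $\one_U$ has cost $j+2$ on $\Omega$. A subanalytic function $h$ on $\Omega$ belongs to $\cL_j$ if, up to a thin set, $\Omega$ is a finite disjoint union of $j$-admissible sets on each of which $h$ has cost $j$.

The class $\cA_j$ consists of the functions $\Phi(v_1,\ldots,v_k)$, where $k\ge1$, $v_i\in\cL_j$, and $\Phi:\R^k\to\R$ is semi-algebraic.
\end{defin}

No continuity of $\Phi$ is assumed. A semi-algebraic function of elements of $\cA_j$ lies in $\cA_j$. Clearly $\cL_j\subset\cL_{j+1}$ and $\cL_j\subset\cA_j\subset\cA_{j+1}$.

\begin{lem} \label{lem:levels}
The class $\cL_j$ is a ring which contains the polynomials and is stable under $h\mapsto h^*$ and $h\mapsto\sign h$.

Moreover, let $h,u_1,\ldots,u_\ell\in\cL_j$ with $0\le u_i\le1$, let $\alpha\in(\Q\cap[0,1))^\ell$, and let $G$ be a standard series. Then the function
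$$
h\,u^\alpha G(u),\qquad u^\alpha=u_1^{\alpha_1}\cdots u_\ell^{\alpha_\ell},
$$
has cost $j+2$ on $\Omega$ and belongs to $\cA_{j+1}$.
\end{lem}

\begin{proof}
Numbers refer to Lemma \ref{lem:calculus}. By (1), intersections of $j$-admissible sets are $j$-admissible. So finitely many elements of $\cL_j$ have a common partition, and the assertions on sums, products and $h^*$ follow from (1).

Let $U$ be a piece of the partition for $h$. On $U$ the indicators of $\{h>0\}$, $\{h=0\}$ and $\{h<0\}$ are polynomials in $\sign h$. By (3) and (4), the interiors of these three subsets of $U$ are $j$-admissible. They cover $U$ up to a thin set, and $\sign h$ is constant on each. Hence $\sign h\in\cL_j$.

Finally take a common partition for $h$ and the $u_i$. By (2), $G(u)$ has cost $j+1$ on each piece. So $G(u)\in\cL_{j+1}$ and $hu^\alpha G(u)\in\cA_{j+1}$. By (1) and (3) this product has cost $j+2$ on each piece, and by (4) it has cost $j+2$ on $\Omega$.
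\end{proof}

\subsection{Resolution of singularities and the proof of Proposition \ref{prp:cost2}}

We use Hironaka's theorem \cite{Hi} in the following form.

\begin{thm} \label{thm:hironaka}
Let $Z^\circ$ be a smooth irreducible affine variety of dimension $\ell$ over $\R$. Then $Z^\circ$ is a Zariski open subset of a smooth irreducible projective variety $W$ over $\R$ with the following property. At each point $p\in W(\R)$ the local ring has a regular system of parameters $u_1,\ldots,u_\ell$ such that, near $p$, the set $W\setminus Z^\circ$ is contained in $\{u_1\cdots u_\ell=0\}$.
\end{thm}

What matters for us is that the coordinates $u_i$ are {\it rational functions}, so that passing to them costs nothing. The next lemma is proved by Jung's method of resolving the discriminant.

\begin{lem} \label{lem:jung}
Let $\Phi:\R^k\to\R^m$ be semi-algebraic and let $F:\R^m\to\R$ be restricted analytic. Then $\R^k$ has a finite partition into semi-algebraic sets $Y$, on each of which
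\begin{equation}\label{eq:jung}
F\circ\Phi=\sum_\alpha u^\alpha G_\alpha(u).
\end{equation}
Here $u_1,\ldots,u_\ell$ are rational functions, depending on $Y$, whose denominators do not vanish on $Y$ and which map $Y$ into $[0,1]$. The sum is over a finite subset of $(\Q\cap[0,1))^\ell$, and the $G_\alpha$ are standard series.
\end{lem}

\begin{proof}
The property passes to subsets of $Y$, so a finite covering is enough. We show by induction on $\ell=\dim Z$ that every real algebraic set $Z\subset\R^k$ has such a covering. Finite sets are trivial, so let $Z$ be irreducible with $\ell\ge1$. By induction we are free to omit a proper algebraic subset of $Z$. Let $K$ be the compact set in the definition of $F$.

The graph of each component $\Phi_i$ over $Z$ has dimension $\ell$. Hence some nonzero polynomial in one variable $T$, with coefficients in the ring $\R[Z]$, vanishes on this graph. Let $P\in\R(Z)[T]$ be the monic square-free part of the product of these polynomials. Remove a hypersurface from the affine variety of $\R[Z]$ so that the remaining variety $Z^\circ$ has the following properties:
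\begin{itemize}
\item $Z^\circ$ is smooth, the coefficients of $P$ are regular on $Z^\circ$, and the discriminant of $P$ has no zero on $Z^\circ(\C)$;
\item on $Z^\circ(\R)$ each $\Phi_i$ is continuous and is a root of $P$;
\item $\Phi^{-1}(K)$ is open and closed in $Z^\circ(\R)$.
\end{itemize}
This is possible because the discontinuities of $\Phi|_Z$ and the boundary of $\Phi^{-1}(K)$ in $Z$ have dimension less than $\ell$.

Let $W$ be given by Theorem \ref{thm:hironaka}, and fix $p\in W(\R)$. The parameters $u_i\in\R(Z)$ are holomorphic coordinates on a small polydisk about $p$, in which the real points are those with real coordinates. Outside the coordinate hyperplanes the roots of $P$ form an unramified covering. Fix signs $\varepsilon_i=\pm1$, put $q=(\deg P)!$, and substitute
$$
u_i=\varepsilon_is_i^q,\qquad i=1,\ldots,\ell.
$$
This kills the monodromy, so the roots become single-valued functions of $s$. They are bounded by $1$ plus the maximum modulus of the coefficients of $P$. Therefore each root becomes holomorphic near $s=0$ after multiplication by a power of $s_1\cdots s_\ell$.

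The real orthant $\{\varepsilon_iu_i>0\mbox{ for all }i\}$ in the polydisk is a connected subset of $Z^\circ(\R)$. We parametrize it by positive $s_i$. On it, each $\Phi_i$ coincides with one of the roots. If $\Phi$ maps the orthant outside $K$, then $F\circ\Phi=0$ there. Otherwise $\Phi$ maps it into $K$, and the roots in question are bounded on it. They then have no pole along any $\{s_i=0\}$. Indeed, the leading Laurent coefficient in $s_i$ would be nonzero for some small positive values of the other variables, and the root would be unbounded as $s_i\to0^+$.

Thus $\Phi$ is analytic at $s=0$, with value in $K$, and near $s=0$ the function $F\circ\Phi$ on the orthant is a convergent real power series in $s$. Sort its terms according to the residues of the exponents modulo $q$, and replace $u_i$ by $\varepsilon_iu_i/\rho$ for a small $\rho>0$. We obtain \eqref{eq:jung}, with standard series, on the part of the orthant which lies in a small semi-algebraic neighborhood of $p$.

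Choose this neighborhood to serve for all $2^\ell$ orthants. Finitely many such neighborhoods cover the compact set $W(\R)$. Write each $u_i$ which occurs as a quotient of polynomials on $\R^k$, neither of them vanishing identically on $Z$. Omit from $Z$ the zeros of all these polynomials and the complement of $Z^\circ(\R)$. The orthants cover what is left.
\end{proof}

Since $\cA_0$ contains all semi-algebraic functions on $\Omega$, Proposition \ref{prp:cost2} is contained in the case $j=0$ of the following statement.

\begin{prp} \label{prp:key}
Let $a_1,\ldots,a_m\in\cA_j$ and let $F$ be restricted analytic. Then $F(a_1,\ldots,a_m)$ has cost $j+2$ on $\Omega$ and belongs to $\cA_{j+1}$. Furthermore, every element of $\cA_j$ has cost $j+2$ on $\Omega$.
\end{prp}

\begin{proof}
Write $(a_1,\ldots,a_m)=\Phi(v)$ with $\Phi$ semi-algebraic and $v\in\cL_j^k$, and apply Lemma \ref{lem:jung}. For each piece $Y$, the function $\one_Y(v)$ is a polynomial in the signs of polynomials in $v$, so it lies in $\cL_j$. If $u_i=P_i/Q_i$, then also
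$$
\tilde u_i=\one_Y(v)\,P_i(v)\,Q_i(v)^*\in\cL_j,\qquad 0\le\tilde u_i\le1 .
$$
Now $F(\Phi(v))$ is a finite sum of terms $\one_Y(v)\,\tilde u^\alpha G_\alpha(\tilde u)$, and Lemma \ref{lem:levels} gives the first assertion.

Taking $F(t)=t$ on $I$, we see that elements of $\cA_j$ with values in $I$ have cost $j+2$. An arbitrary $a\in\cA_j$ is the quotient of two of these, namely $a/(1+a^2)$ and $1/(1+a^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prp:uniform}}

We evaluate one approximant at several points near $x$, most of which avoid $S_\delta$. Small shifts followed by a median are used for a similar purpose in the theory of neural networks \cite{LSYZ}. Approximating the median itself by Newman's method would multiply the degree by $(\log1/\delta)^2$, so we replace it by a rational function of bounded degree.

\begin{lem} \label{lem:shifts}
Let $S\subset\R^d$ be a nonempty compact thin set. There are $\kappa\ge1$ and vectors $v_1,\ldots,v_{2d+1}$ of length at most $1$ with the following property. For all small $\varepsilon>0$ and all $x\in I^d$, at most $d$ of the points $x+\varepsilon v_i$ lie in $S_{\varepsilon^\kappa}$.
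\end{lem}

\begin{proof}
Let $A$ range over the subsets of $\{1,\ldots,2d+1\}$ with $d+1$ elements. Call a tuple $v=(v_i)$ bad if there are $A$ and $x\in I^d$ with $x+v_i\in S$ for all $i\in A$. For a given $A$, the possible tuples $(v_i)_{i\in A}$ form a set of dimension at most
$$
d+(d+1)(d-1)<d(d+1).
$$
So the bad tuples form a subanalytic set of measure zero. Almost every ray from the origin meets it in a null set, hence in a finite set. Let $v$ be the unit vector of such a ray. By compactness, the subanalytic function
$$
\varepsilon\mapsto\min_{x\in I^d}\ \min_A\ \max_{i\in A}\ \dist(x+\varepsilon v_i,S)
$$
is positive for small $\varepsilon>0$. By its Puiseux expansion it is at least $\varepsilon^\kappa$ for some $\kappa$ and all small $\varepsilon$.
\end{proof}

\begin{lem} \label{lem:median}
For each $\tau>0$ there is a rational function $M_\tau$ on $\R^{2d+1}$, with positive denominator and of degree at most $C_d$, with the following property. If $|z_i-b|\le\tau$ for at least $d+1$ indices $i$, then $|M_\tau(z)-b|\le C_d\tau$. The constant $C_d$ depends only on $d$.
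\end{lem}

\begin{proof}
With $A$ as above, put
$$
D_A^2=\sum_{i,j\in A}(z_i-z_j)^2,\qquad w_A=\frac1{\tau^2+D_A^2},\qquad
M_\tau(z)=\frac{\sum_Aw_A\,z_{\min A}}{\sum_Aw_A}.
$$
Let $A_0$ consist of $d+1$ indices with $|z_i-b|\le\tau$. Every $A$ meets $A_0$, so $|z_{\min A}-b|\le\tau+D_A$. Hence $w_A|z_{\min A}-b|\le2/\tau$ for every $A$. On the other hand $w_{A_0}\ge\tau^{-2}/(1+4(d+1)^2)$. The bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:uniform}]
Put $h=f\circ\pi$, and let $\beta\le1$ be a H\"older exponent of $f$. For $x\in X$ and $x'\in\Omega$ we have $|\pi(x')-x|\le2|x'-x|$, and so
$$
|h(x')-f(x)|\le C|x'-x|^\beta .
$$
Apply Lemma \ref{lem:shifts} to the set $S$ which Definition \ref{def:cost} gives for $h$. For small $\varepsilon$ let $P/Q$ be the approximant of $h$ for $\delta=\varepsilon^\kappa$. Put $R=PQ/(Q^2+\eta)$, with $\eta>0$ so small that $|h-R|\le2\delta$ on $\Omega\setminus S_\delta$.

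For every $x\in X$, at least $d+1$ of the numbers $R(x+\varepsilon v_i)$ lie within $\tau=(C+2)\varepsilon^\beta$ of $f(x)$. By Lemma \ref{lem:median}, the rational function
$$
M_\tau\big(R(x+\varepsilon v_1),\ldots,R(x+\varepsilon v_{2d+1})\big)
$$
differs from $f$ by $O(\varepsilon^\beta)$ on all of $X$. Its denominator is positive on $\R^d$ and its degree is at most $C'(\log1/\varepsilon)^\gamma$. For large $n$ take $\varepsilon=\exp(-(n/C')^{1/\gamma})$. The remaining values of $n$ are absorbed in the constant.
\end{proof}

\section{Rational approximation of subanalytic functions} \label{sec:sub}

For subanalytic functions we obtain the monomial form by preparation, one variable at a time, as is done for real sets in \cite{CFY}. The monomial coordinates $y-\theta(x)$ are no longer rational, and the centers $\theta$ have to be approximated in their turn. Proposition \ref{prp:key} will show that each new variable costs only one more factor $\log1/\delta$.

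\subsection{Preparation and the proof of Theorem \ref{thm:sub}}

The following result is due to Parusi\'nski \cite{P} and to Lion and Rolin \cite{LR}; see also \cite{M}.

\begin{thm}[Preparation] \label{thm:prep}
Let $h:\R^m\times\R\to\R$ be subanalytic. Up to a subanalytic set of dimension at most $m$, the space $\R^{m+1}$ is a finite disjoint union of open subanalytic cells
$$
V=\{(x,y)\mid x\in B,\ \lambda_1(x)<y<\lambda_2(x)\},
$$
with infinite walls allowed, on each of which
\begin{equation}\label{eq:prep}
h(x,y)=A(x)\,|y-\theta(x)|^r\,F(\psi(x,y)),
\end{equation}
$$
\psi(x,y)=\Big(\varphi(x),\ \big|b(x)(y-\theta(x))\big|^{1/p},\ \Big|\frac{c(x)}{y-\theta(x)}\Big|^{1/p}\Big).
$$
Here $r\in\Q$, $p$ is a positive integer, and the functions $A,\theta,b,c$ and the map $\varphi$ are subanalytic on $B$. Furthermore, $y\ne\theta(x)$ on $V$, the map $\psi$ is bounded on $V$, and $F$ is analytic near the closure of $\psi(V)$.
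\end{thm}

We extend functions on $B$ by zero. For $0\le m\le d$, let $\cT_m$ be the class of subanalytic functions on $\Omega$ which depend only on the first $m$ coordinates.

\begin{lem} \label{lem:step}
Suppose that $m<d$ and $\cT_m\subset\cA_j$. Then every function in $\cT_{m+1}$ has cost $j+2$ on $\Omega$ and belongs to $\cA_{j+1}$.
\end{lem}

\begin{proof}
Extend the function by zero to $\R^{m+1}$ and apply Theorem \ref{thm:prep}. The indicator $\one_V$, the function $\one_VA|y-\theta|^r$ and the components of $\one_V\psi$ are semi-algebraic functions of $y$ and of elements of $\cT_m$. So they lie in $\cA_j$. We may take $F$ restricted analytic. Apply Proposition \ref{prp:key} and sum over $V$.
\end{proof}

The class $\cT_0$ consists of the constants, so the lemma gives $\cT_1\subset\cA_1$ and $\cT_2\subset\cA_2$. The last inclusion can be improved, and this is needed for the sharp exponent.

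\begin{prp} \label{prp:plane}
For $d\ge2$ one has $\cT_2\subset\cA_1$.
\end{prp}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
We may assume that $X\subset I^d$. Choose a subanalytic nearest point map $\pi:\Omega\to X$. By Proposition \ref{prp:plane} and Lemma \ref{lem:step}, $\cT_m\subset\cA_{m-1}$ for $2\le m\le d$. Together with $\cT_1\subset\cA_1$ this gives
$$
\cT_{d-1}\subset\cA_j,\qquad j=\max(1,d-2).
$$
By Lemma \ref{lem:step}, $f\circ\pi$ has cost $j+2=\max(3,d)$. Proposition \ref{prp:uniform} now gives the first assertion.

For the second assertion choose $\pi$ semi-algebraic. By Proposition \ref{prp:key}, the functions $g_i\circ\pi$ lie in $\cA_1$. Hence so does $f\circ\pi$, which therefore has cost $3$.
\end{proof}

\subsection{Two variables and the proof of Proposition \ref{prp:plane}}

The gain comes from the fact that a center depending on one variable can be replaced by a finite part of its Puiseux series.

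\begin{proof}[Proof of Proposition \ref{prp:plane}]
We work in the square $(-2,2)^2$. Since $\cT_1\subset\cA_1$, cell decomposition shows that the indicator of any subanalytic subset of the square lies in $\cA_1$. So we may pass to finite subanalytic partitions at will. Apply Theorem \ref{thm:prep} with $m=1$, and intersect the cell $V$ with the square. The first two factors in \eqref{eq:prep} agree on $V$ with elements of $\cA_1$. It remains to show that $F\circ\psi$ does so piecewise.

Call a function on a set $V'$ {\it simple} if it equals $G\circ a$, where $a$ is a semi-algebraic map, bounded on $V'$, and $G$ is analytic near the closure of $a(V')$. By Proposition \ref{prp:key} with $j=0$, a simple function agrees on $V'$ with an element of $\cA_1$. If we substitute simple functions in a function analytic near the closure of their joint range, the result is simple.

We claim that the components of $\varphi$ and the bounded functions
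$$
g_1=b(x)(y-\theta(x)),\qquad g_2=c(x)/(y-\theta(x))
$$
are piecewise simple on $V$. By compactness of $[-2,2]$ it suffices to prove this over a sufficiently small one-sided neighborhood of each point $x_0$. There the functions of $x$ are convergent Laurent series in $s=|x-x_0|^{1/q}$, for some $q$, with finite principal parts. The map $\varphi$ is bounded, hence analytic in $s$, and its components are simple.

Suppose that $b=s^kb_0(s)$ with $b_0$ analytic and $b_0(0)\neq0$. Write
\begin{equation}\label{eq:trunc}
\theta=\theta_0(s)+s^{|k|+1}\eta(s),
\end{equation}
where $\theta_0$ is a Laurent polynomial and $\eta$ is analytic at $0$. The function $t=s^k(y-\theta_0(s))$ is semi-algebraic, and
$$
g_1=b_0(s)\big(t-s^{|k|+k+1}\eta(s)\big).
$$
Since $g_1$ is bounded, so is $t$ for small $s$. Thus $g_1$ is simple.

Similarly, if $c=s^kc_0(s)$ with $c_0(0)\neq0$, use \eqref{eq:trunc} for this $k$ and put $t=s^{-k}(y-\theta_0(s))$. Then
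$$
g_2=\frac{c_0(s)}{t-s^{|k|-k+1}\eta(s)} .
$$
Since $g_2$ is bounded, $|t|$ is bounded away from zero for small $s$. After shrinking the range of $s$ once more, $g_2$ is an analytic function of $(s,1/t)$ near the closure of the range of this bounded map. The cases $b\equiv0$ and $c\equiv0$ are trivial, and the claim is proved.

After a further partition, and changes of sign, we may assume that $g_1,g_2\ge0$. Near each point of the closure of the range of $(\varphi,g_1,g_2)$ we can write
$$
F(\varphi,g_1^{1/p},g_2^{1/p})=\sum_{0\le i,j<p}g_1^{i/p}g_2^{j/p}\,F_{ij}(\varphi,g_1,g_2)
$$
with $F_{ij}$ analytic. Indeed, if $g_1$ is positive at that point, then $g_1^{1/p}$ is analytic. If it is zero, we sort the Taylor series of $F$ by the residue modulo $p$ of the corresponding exponent. The same applies to $g_2$. Cover the closure of the range by finitely many small boxes, and partition accordingly. On each piece the functions $F_{ij}(\varphi,g_1,g_2)$ are simple. So $F\circ\psi$ is a semi-algebraic function of simple functions there, and it agrees with an element of $\cA_1$.
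\end{proof}

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:alg}} \label{sec:lower}

Both proofs rest on the integral which Newman \cite{N} used for the lower bound in \eqref{eq:newman}. It shows that resolving one corner to accuracy $\delta$ takes about $(\log1/\delta)^2$ zeros. Zeros are counted with multiplicity.

\begin{lem} \label{lem:newman}
Let $H$ be a nonzero polynomial in one variable, and suppose that $|H(t)|\le e^{-M}|H(-t)|$ for $0<a\le t\le b$. Then
$$
M\log(b/a)\le\frac{\pi^2}{2}\deg H .
$$
Furthermore, if $\rho\ge2b$ and $H$ has $N$ zeros in the disk $|t|\le\rho$, then
$$
M\log(b/a)\le\frac{\pi^2}{2}N+\frac{4b}{\rho}\deg H .
$$
\end{lem}

\begin{proof}
Summing over the zeros $\zeta$ of $H$, we have
$$
M\log(b/a)\le\int_a^b\log\Big|\frac{H(-t)}{H(t)}\Big|\frac{dt}t\le\sum_\zeta\int_a^b\log\Big|\frac{t+|\zeta|}{t-|\zeta|}\Big|\frac{dt}t .
$$
Each term is at most $\int_0^\infty\log|\frac{t+1}{t-1}|\frac{dt}{t}=\pi^2/2$. If $|\zeta|>\rho$, the logarithm is at most $4t/\rho$, and the term is at most $4b/\rho$.
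\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

We construct a function which has very many corners along certain curves of low degree. Let $T_k$ be the Chebyshev polynomial, $T_k(\cos\vartheta)=\cos k\vartheta$. The next lemma says that each corner has to be paid for separately. It is close to Gonchar's estimate of Zolotarev numbers by the capacity of a condenser \cite{G69}.

\begin{lem} \label{lem:cheb}
Let $w=e^{-L}\le1/2$, and let $r=P/Q$ have degree at most $N$, with $Q\ne0$ on $I$. If $\big|r-|T_K|\big|\le2w^3$ on $I$, then
$$
N\ge K\big(2L^2/\pi^2-1\big).
$$
\end{lem}

\begin{proof}
Put $A=P-T_KQ$ and $B=P+T_KQ$. These are nonzero polynomials of degree at most $N+K$. On $I$ we have $|A|\le w|B|$ where $T_K\ge w$, and $|B|\le w|A|$ where $T_K\le-w$. Define
$$
\hat A(t)=\prod_{T_K(x)=t}A(x),\qquad\hat B(t)=\prod_{T_K(x)=t}B(x).
$$
Up to a nonzero constant, $\hat A(t)$ is the product of $t-T_K(\xi)$ over the zeros $\xi$ of $A$. So it is a polynomial of the same degree as $A$, and likewise for $\hat B$. For $t\in I$ all $K$ solutions of $T_K(x)=t$ lie in $I$. Hence $H(t)=\hat A(t)\hat B(-t)$ satisfies $|H(t)|\le w^{2K}|H(-t)|$ on $[w,1]$. Lemma \ref{lem:newman} gives $2KL^2\le\pi^2(N+K)$.
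\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $m=\max(1,d-2)$, so that $m+2=\max(3,d)$. Given integers $k_\nu\ge m+5$ for $\nu\ge1$, define
$$
D_1=1,\qquad D_{\nu+1}=k_\nu D_\nu,\qquad w_\nu=e^{-D_{\nu+1}},\qquad
n_\nu=\Big\lfloor\frac{D_{\nu+1}^{\,m+2}}{6D_\nu^{\,m+1}}\Big\rfloor .
$$
We choose the $k_\nu$ one after another, so large that $\omega(n_\nu)\ge12D_\nu$.

We first build analytic functions of Liouville type. Put $p_{0,\nu}(t)=t$ for all $\nu$, and for $1\le i\le m$ put
$$
p_{i,1}=0,\qquad p_{i,\nu+1}=p_{i,\nu}-w_\nu\,p_{i-1,\nu}\circ T_{k_\nu}.
$$
We have $w_1\le e^{-6}$ and $w_{\nu+1}\le w_\nu^{m+5}$, so $\sum w_\nu\le1/2$. By induction, $\deg p_{i,\nu}\le D_\nu$, and $|p_{i,\nu}|\le1/2$ on $I$ for $i\ge1$. The difference $p_{i,\nu+1}-p_{i,\nu}$ has degree at most $D_{\nu+1}$ and is bounded by $w_\nu$ on $I$. By Bernstein's inequality it is bounded by $(2/e)^{D_{\nu+1}}$ in the ellipse with foci $\pm1$ whose semi-axes have sum $2$. Hence $g_i=\lim_\nu p_{i,\nu}$ is analytic near $I$, and
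\begin{equation}\label{eq:liouville}
\Big|\frac{p_{i,\nu}-g_i}{w_\nu}-p_{i-1,\nu}\circ T_{k_\nu}\Big|\le2w_\nu^{m+4}\quad\mbox{on } I .
\end{equation}

Let $\chi(t)=\max(-1,\min(t,1))$. For $w\ne0$ and $1\le l\le m$ define $\Psi_{l,w}:I^{l+1}\to I^l$ by
$$
\Psi_{l,w}(z_0,\ldots,z_l)=\Big(\chi\Big(\frac{z_i-g_i(z_0)}{w}\Big)\Big)_{i=1,\ldots,l}.
$$
For $d\ge3$ and $(z,w)\in I^{m+1}\times I=I^d$, put
$$
f(z,w)=\big|w\cdot(\Psi_{1,w}\circ\cdots\circ\Psi_{m,w})(z)\big|,\qquad f(z,0)=0 .
$$
This function is subanalytic, and it is continuous because $|f|\le|w|$. For $d=2$ put $f(x,y)=|y-g_1(x)|$.

Fix a large $\nu$ and write $k=k_\nu$, $D=D_\nu$, $w=w_\nu$ and $L=kD=\log1/w$. Consider the curves $\Gamma_l=(p_{0,\nu},\ldots,p_{l,\nu}):I\to I^{l+1}$. By \eqref{eq:liouville}, in the maximum norm,
$$
\|\Psi_{l,w}\circ\Gamma_l-\Gamma_{l-1}\circ T_k\|\le2w^{m+4}.
$$
Each $\Psi_{l,w}$ has Lipschitz constant at most $\Lambda/w$, with $\Lambda$ independent of $\nu$. Also $\Gamma_0(t)=t$, and the $m$-th iterate of $T_k$ is $T_K$ with $K=k^m$. It follows that $\Psi_{1,w}\circ\cdots\circ\Psi_{m,w}\circ\Gamma_m$ differs from $T_K$ by $O(w^5)$. Put $\Gamma=(\Gamma_m,w)$ if $d\ge3$, and $\Gamma=\Gamma_1$ if $d=2$. For large $\nu$ we obtain
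$$
\big|w^{-1}f\circ\Gamma-|T_K|\big|\le w^3\quad\mbox{on } I .
$$
For $d=2$ this is immediate from \eqref{eq:liouville}.

Now suppose that a rational function $R$ of degree at most $n$ approximates $f$ within $w^4$ on $I^d$. Then $w^{-1}R\circ\Gamma$ has degree at most $nD$, and Lemma \ref{lem:cheb} applies to it. For large $\nu$ it gives
$$
n\ge\frac KD\Big(\frac{2L^2}{\pi^2}-1\Big)>\frac{KL^2}{6D}=\frac{L^{m+2}}{6D^{m+1}}\ge n_\nu .
$$
Therefore $E_{n_\nu}(f,I^d)\ge e^{-4L}$. Finally, $n_\nu\ge L^{m+2}/(12D^{m+1})$, so
$$
4L\le12D\,n_\nu^{1/(m+2)}\le\omega(n_\nu)\,n_\nu^{1/(m+2)} .
$$
Since $n_\nu\to\infty$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

We show that a fixed proportion of the zeros of an auxiliary polynomial must gather near the graph of $g$. Algebraicity then follows from a lower bound on Lelong numbers, a device which goes back to Bombieri \cite{Bo}. We use the following consequence of Siu's theorem \cite{Siu} and Chow's theorem, applied to the extension of the current $dd^cv$ to projective space.

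\begin{thm} \label{thm:siu}
Let $v\not\equiv-\infty$ be plurisubharmonic on $\C^d$, with $v(z)\le C\log(2+\|z\|)$ for some $C$. For each $\lambda>0$, the points at which the Lelong number of $v$ is at least $\lambda$ lie in an algebraic hypersurface.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Let $n$ run through the large integers for which the assumed bound holds. Put $L=c\sqrt n/3$ and $w=e^{-L}$. Choose $R$ of degree at most $n$ with $|f-R|\le w^3$ on $I^d$, and write
$$
\frac{R(x,y+w)-R(x,y-w)}{2w}=\frac{P(x,y)}{Q(x,y)},\qquad\deg P,\deg Q\le2n,
$$
where $Q$ is the product of the two shifted denominators. For $x\in I^{d-1}$ and $w\le|y-g(x)|\le1/4$, this quotient is within $w^2$ of $\sign(y-g(x))$.

Put $A=P-Q$ and $B=P+Q$. For fixed $x\in I^{d-1}$, the polynomial
$$
H(t)=A(x,g(x)+t)\,B(x,g(x)-t)
$$
satisfies $H(-t)\neq0$ and $|H(t)|\le w^2|H(-t)|$ for $w\le t\le1/4$. Apply Lemma \ref{lem:newman} with $a=w$, $b=w^{1/2}$ and $\rho=w^{1/4}$. We get
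$$
L^2\le\frac{\pi^2}2N+16\,n\,w^{1/4},
$$
and the last term tends to zero. So there is $c_1>0$ such that, for large $n$ and every $x\in I^{d-1}$, the polynomial $G_n=AB$, viewed as a polynomial in $y$, has at least $c_1n$ zeros within $w^{1/4}$ of $g(x)$. Normalize $G_n$ so that its maximum modulus on the closed polydisk of radius $2$ in $\C^d$ is $1$.

Choose $0<r\le1$ so that $g$ is holomorphic with $|g|\le1$ on the polydisk of radius $r$ in $\C^{d-1}$. Then $|G_n(x,g(x)+t)|\le1$ for $x$ in this polydisk and $|t|\le1$. For real $x$, division by the Blaschke factors of the zeros just found gives
$$
|G_n(x,g(x)+t)|\le(3|t|)^{c_1n},\qquad t\in\C,\quad w^{1/4}\le|t|\le1/4 .
$$
By the two constants theorem, a holomorphic function bounded by $1$ in a disk and by $\varepsilon\le1$ on a diameter is bounded by $\varepsilon^\vartheta$ in the concentric disk of half the radius, where $\vartheta>0$ is absolute. Apply this to $x_1,\ldots,x_{d-1}$ in turn, with $t$ fixed. With $\lambda=c_1\vartheta^{d-1}$ and $v_n=n^{-1}\log|G_n|$ we obtain
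\begin{equation}\label{eq:lelong}
v_n(x,y)\le\lambda\log\big(3|y-g(x)|\big)
\end{equation}
for all complex $(x,y)$ with $|x_i|<r/2$ and $w^{1/4}\le|y-g(x)|\le1/4$.

The functions $v_n$ are plurisubharmonic, with maximum $0$ on the polydisk of radius $2$. Since $\deg G_n\le4n$, they satisfy $v_n(z)\le4\log^+(\|z\|/2)$ in the maximum norm. By the compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Ho}, a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic $v\not\equiv-\infty$ with the same growth.

The limit satisfies \eqref{eq:lelong} almost everywhere on the set $|x_i|<r/2$, $|y-g(x)|<1/4$, and hence everywhere on it, by the mean value inequality. Near a point $z_0$ of the graph of $g$ we have $|y-g(x)|\le C\|z-z_0\|$. So the Lelong number of $v$ is at least $\lambda$ at every point of the graph over $|x_i|<r/2$. By Theorem \ref{thm:siu}, a nonzero polynomial vanishes on this part of the graph, and by analytic continuation on the whole graph.
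\end{proof}

\subsection{} \label{sec:questions}

Two questions are left open by these arguments. First, the constants in Theorem \ref{thm:sa} depend on a resolution of singularities, and we have no explicit bound for them in terms of the complexity of $f$. Second, the functions in Theorem \ref{thm:sharp} are built from series which are exceptionally well approximated by polynomials, and a familiar function may behave better. For $f=|y-e^x/6|$, Theorems \ref{thm:alg} and \ref{thm:sub} show that $-\log E_n(f,I^2)$ is at least of order $n^{1/3}$ and is $o(n^{1/2})$. We do not know its order of growth.

\begin{thebibliography}{99}

\bibitem{BRS} R. Beigel, N. Reingold and D. Spielman, {\it PP is closed under intersection}, J. Comput. System Sci. {\bf 50} (1995), 191--202.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real algebraic geometry}, Springer, 1998.

\bibitem{Bo} E. Bombieri, {\it Algebraic values of meromorphic maps}, Invent. Math. {\bf 10} (1970), 267--287.

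\bibitem{BHH} N. Boull\'e, A. Herremans and D. Huybrechs, {\it Multivariate rational approximation of functions with curves of singularities}, SIAM J. Sci. Comput. {\bf 46} (2024).

\bibitem{CFY} R. Cluckers, O. Friedland and Y. Yomdin, {\it Doubling coverings via resolution of singularities and preparation}, arXiv preprint, March 2019.

\bibitem{DY} R. A. DeVore and X. M. Yu, {\it Multivariate rational approximation}, Trans. Amer. Math. Soc. {\bf 293} (1986), 161--169.

\bibitem{DM} L. van den Dries and C. Miller, {\it Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

\bibitem{G67} A. A. Gonchar, {\it On the rapidity of rational approximation of continuous functions with characteristic singularities}, Mat. Sb. {\bf 73} (1967), 630--638.

\bibitem{G69} A. A. Gonchar, {\it Zolotarev problems connected with rational functions}, Mat. Sb. {\bf 78} (1969), 640--654.

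\bibitem{GT} A. Gopal and L. N. Trefethen, {\it Solving Laplace problems with corner singularities via rational functions}, SIAM J. Numer. Anal. {\bf 57} (2019), 2074--2094.

\bibitem{Hi} H. Hironaka, {\it Resolution of singularities of an algebraic variety over a field of characteristic zero, I, II}, Ann. of Math. {\bf 79} (1964), 109--326.

\bibitem{Ho} L. H\"ormander, {\it Notions of convexity}, Birkh\"auser, 1994.

\bibitem{LR} J.-M. Lion and J.-P. Rolin, {\it Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier {\bf 47} (1997), 859--884.

\bibitem{LSYZ} J. Lu, Z. Shen, H. Yang and S. Zhang, {\it Deep network approximation for smooth functions}, SIAM J. Math. Anal. {\bf 53} (2021), 5465--5506.

\bibitem{M} D. J. Miller, {\it A preparation theorem for Weierstrass systems}, Trans. Amer. Math. Soc. {\bf 358} (2006), 4395--4439.

\bibitem{N} D. J. Newman, {\it Rational approximation to $|x|$}, Michigan Math. J. {\bf 11} (1964), 11--14.

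\bibitem{P} A. Parusi\'nski, {\it Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. {\bf 27} (1994), 661--696.

\bibitem{Siu} Y.-T. Siu, {\it Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. {\bf 27} (1974), 53--156.

\bibitem{St} H. Stahl, {\it Best uniform rational approximation of $x^\alpha$ on $[0,1]$}, Acta Math. {\bf 190} (2003), 241--306.

\bibitem{ST} P. Sz\"usz and P. Tur\'an, {\it On the constructive theory of functions, II, III}, Studia Sci. Math. Hungar. {\bf 1} (1966).

\bibitem{Te} M. Telgarsky, {\it Neural networks and rational functions}, arXiv:1706.03301.

\bibitem{Tr} L. N. Trefethen, {\it Rational approximation}, arXiv:2501.00902.

\end{thebibliography}

\end{document}
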